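\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,a4}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\pa}{\partial}
\newcommand{\OPD}{$\Psi$DO}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{defi}{Definition}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{coro}{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem{exem}{Example}[section]
\newenvironment{demo}{\par\noindent{\it Proof.--} }{\hfill$\square$\par\medskip}

\begin{document}

\title{Passive imaging with an unknown noise:\\
recovering the medium from a small array}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

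\begin{abstract}
A damped wave on a closed Riemannian manifold is driven by a stationary
noise and recorded on an arbitrarily small open set. The manifold, the
damping, the location of the noise and its covariance are all unknown.
We prove that the correlation of the record determines the manifold up to
isometry, within the class of models where almost every ray meets the noise
and also meets the array or the quiet region around it. This class contains
all ergodic geodesic flows, however small the noisy region. The conclusion
fails if an arbitrarily small positive fraction of the rays may miss the
noise. In negative curvature, and for a white noise of unknown strength,
we also recover the damping, the exact Green function and the strength of
the noise.
\end{abstract}

\section*{Introduction}

Let $u$ solve the damped wave equation
\[ u_{tt}+2a(x)u_t-\Delta u=f \]
on a Riemannian manifold $(X,g)$, where $f$ is a stationary random field.
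Sensors fill an open set $O\subset X$, the {\it array}. They record the
velocity $u_t$, from which one forms the correlation
\[ C_{A,B}(\tau)=\E\big(u_t(t,A)\,u_t(t-\tau,B)\big),\qquad A,B\in O . \]
The problem of passive imaging is to find the medium from these data.

If $f$ is a homogeneous white noise and $a$ is constant, the correlation is
essentially the Green function. Real noises are localized and directional,
and nobody knows their statistics. For such noises, Colin de Verdi\`ere
\cite{CdV1,CdV2} showed that at high frequency the correlation is the wave
propagator composed with a pseudo-differential operator (\OPD) $\Pi$, whose
symbol is the noise accumulated along the rays. He deduced that the
correlations between {\it all} pairs of points of $X$ determine the ray
dynamics on the part of phase space reached by the noise. Related asymptotic
results, which yield travel times between sensors, are in \cite{BGP,GP}.
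They leave open whether a small array determines the medium far from the
sensors, or whether a change of medium can be compensated by a change of noise.

Our main result is that no such compensation is possible for the geometry,
provided that, in the models compared, almost every ray meets the noise and
also meets the array or a noise-free region connected to it. The correlation
on $O$ then determines $(X,g)$ up to isometry. The topology, the damping and
the noise are unknown, and the noise may vanish near the array. There is no
small parameter, and trapped rays and conjugate points are allowed. A set of
rays of positive measure may miss the array altogether.

The exact uniqueness theorems which we know for stationary noise use some
knowledge of the source. Helin, Lassas, Oksanen and Saksala \cite{HLOS}
recover a metric from a known white noise which acts on the array itself.
Agaltsov, Hohage and Novikov \cite{AHN} start from the imaginary part of the
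Green function, which amounts to equipartition. M\"uller and Hohage
\cite{MH} allow unknown interior sources and recover a potential in $\R^3$,
using two surfaces which enclose the unknown region and an additional exterior
noise of known covariance. In a deterministic setting, Feizmohammadi and
Krupchyk \cite{FK} recover a potential on a known manifold from one generic
wave, if the array observes all eigenfunctions and satisfies an antipodal
condition.

Even with {\it controlled} sources, the problem is delicate when the sources
are away from the receivers. Uniqueness is proved in \cite{LO,LNOY,Yl} under
exact controllability or under lower bounds for all eigenfunctions, and Ylinen
\cite{Yl} shows that it is false in general.

Our proof has two parts. The boundary control method \cite{BK,KKL} needs the
energy of the wave which a source placed in $O$ would create, and Lassas and
Oksanen \cite{LO} observed that a comparable quantity is enough. We obtain a
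substitute from {\it linear prediction}: we project the future of the record on
its past, as in stochastic realization theory \cite{Ak,LP}. By unique
continuation, this past contains the remote past of the whole quiet region
around the array. A truncated version of $\Pi$ then shows that the variance of
the prediction controls the energy microlocally, outside a null set of rays.
The second part deals with this null set, on which the exponentially large
waves of the boundary control method could concentrate. We show that two
different geometries would produce more such waves than Weyl's law allows.

Section \ref{sec:model} describes the model and states the results.

Section \ref{sec:hf} collects some facts about high frequency waves.

In Section \ref{sec:pred}, we study the prediction seminorm.

Section \ref{sec:metric} contains the recovery of the metric, and Section
\ref{sec:source} that of the damping and of the source.

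Section \ref{sec:counter} gives a counterexample, and Section \ref{sec:open}
lists open problems.

The unique continuation theorems which we use are recalled in Section
\ref{sec:uc}. For \OPD's, Egorov's Theorem and the local Weyl law, we refer to
\cite{Ho,Zw}.

\section{The model and the results}\label{sec:model}

\subsection{The model}

A {\it model} consists of the following objects.
\begin{itemize}
\item $(X,g)$ is a smooth, closed, connected {\it Riemannian manifold} of
dimension $d\geq2$, with a smooth positive density $|dx|$. The Laplacian is
defined by $\int(-\Delta w)\bar w\,|dx|=\int|dw|_g^2\,|dx|$.
\item The {\it damping} $a$ is a smooth positive function on $X$. We put
$P=\pa_t^2+2a\pa_t-\Delta$.
\item The {\it noise} $f$ is a real centered random field on $\R\times X$, with
\[ \E\big(f(\varphi)\overline{f(\psi)}\big)=\langle K\varphi|\psi\rangle,
\qquad \varphi,\psi\in L^2(\R\times X). \]
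The operator $K$ commutes with time translations, and its kernel vanishes for
$|t-t'|>t_0$, for some $t_0>0$. It is the sum of a classical \OPD\ of order $0$
on $\R\times X$ and of a classical \OPD\ of order $0$ acting in $x$ only. Either
term may be absent.
\item The {\it array} $O$ is a non-empty open subset of $X$.
\end{itemize}
These noises are homogeneous versions of those of \cite{CdV1}. The simplest
one is the {\it white noise of strength $q$}, for which $K$ is the
multiplication by a smooth function $q(x)\geq0$.

Let $\Lambda=(1-\Delta)^{1/2}$ and $\cH=H^1(X)\times L^2(X)$, with
$\|(w_0,w_1)\|^2=\|\Lambda w_0\|^2+\|w_1\|^2$. For $V\in\cH$, let $w_V$ be the
solution of $Pw=0$ with Cauchy data $V$ at $t=0$. For all real $t$, we put
\[ \Omega(t)V=(w_V(t),\dot w_V(t)),\qquad G(t)\varphi=w_{(0,\varphi)}(t). \]
The operator $G(t)$ is real, self-adjoint and compact on $L^2(X)$; for $t>0$
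its kernel is the Green function. Since $a>0$, the energy decays exponentially
(see \cite{Le}). Thus, for $t\geq0$,
\begin{equation}\label{equ:decay}
\|\dot w_V(t)\|\leq Ce^{-ct}\|V\|,\qquad \|G(t)-G_\infty\|\leq Ce^{-ct},
\end{equation}
where $G_\infty\varphi$ is the constant $\int\varphi/\int2a$. The recorded field
is the stationary random distribution
\[ u_t(t)=\int_0^\infty\dot G(s)f(t-s)\,ds , \]
and $C_{A,B}(\tau)$ is its correlation, a generalized function of $(\tau,A,B)$.

\subsection{An assumption on the rays}

Let $\phi_t$ be the Hamiltonian flow of $|\xi|_g$. A {\it ray} is an orbit of
$\phi_t$ in $S^\star X$, and ``almost every'' refers to the Liouville measure.
The principal symbol $k(x,\xi,\omega)$ of $K$, where $\omega$ is dual to $t$, is
defined for $\xi\neq0$. It is non-negative, and it is even in $(\xi,\omega)$
because $f$ is real. The power which the noise gives to the rays is
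\[ \kappa(x,\xi)=k(x,\xi,-|\xi|_g). \]

\begin{defi}
The {\rm quiet set} $Q$ is the largest open subset of $X$ such that $f$
vanishes on $\R\times Q$. The {\rm extended array} $\widehat O$ is the union of
$O$ and of the connected components of $Q$ which meet $O$. A model satisfies
{\rm (H)} if
\begin{itemize}
\item[\rm(H1)] almost every ray meets $\{\kappa>0\}$,
\item[\rm(H2)] almost every ray passes over $\widehat O$.
\end{itemize}
\end{defi}

\subsection{Examples}

\begin{exem}{\rm
If the geodesic flow is ergodic, or if $X$ is a flat torus and the noise is
white, (H) holds for every array as soon as $\kappa\not\equiv0$.}
\end{exem}

\begin{exem}{\rm
On any manifold, (H2) holds if $Q$ is connected and meets $O$, and
$X\setminus Q$ contains no complete geodesic. This is the case if the noise
lives in finitely many small disjoint closed balls and $O$ is not contained in
their union.}
\end{exem}

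\begin{exem}{\rm
On the round sphere $S^2$, take a white noise whose strength is positive
exactly on a thin neighbourhood of a closed half great circle. Then (H) holds
for every array in the quiet set, although most rays miss a small array.}
\end{exem}

\subsection{The results}

We compare two models, indexed by $j=1,2$. We say that they have {\it the same
data} if their arrays are identified by a diffeomorphism, so that $O$ is an open
subset of both $X_1$ and $X_2$, and if their correlations agree on
$\R\times O\times O$. The metrics are not assumed to agree on $O$.

\begin{theo}\label{theo:main}
Consider two models which satisfy {\rm (H)} and have the same data.

a) There is an isometry $\Phi:(X_1,g_1)\to(X_2,g_2)$ which is the identity on $O$.

b) Assume also that the $|dx|_j$ are the Riemannian volumes. Then
$a_1-a_2\circ\Phi$ has zero integral over every geodesic segment with both ends
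in $O$. If the dampings are constant, or if the geodesic flow is Anosov, then
$a_1=a_2\circ\Phi$, so that $\Phi$ identifies the two Green functions
everywhere.
\end{theo}

Once the medium is known, the source is found without any assumption on the rays.

\begin{theo}\label{theo:source}
In a given medium $(X,g,|dx|,a)$, two white noises which have the same
correlation on a non-empty open set have the same strength.
\end{theo}

Anosov geodesic flows are ergodic, so the two theorems give:

\begin{coro}
Consider the closed connected manifolds with Anosov geodesic flow, for instance
those of negative curvature, with their Riemannian volume, a smooth damping
$a>0$ and a white noise of strength $q\not\equiv0$. In this class, the
correlation on any non-empty open set determines $(X,g,a,q)$ up to isometry.
\end{coro}

Full measure is the right condition in (H1):

\begin{theo}\label{theo:counter}
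Let $d\geq2$ and $\eta>0$. There are two models with the same data, which
satisfy {\rm (H2)}, in which all rays but a fraction less than $\eta$ meet
$\{\kappa>0\}$, and for which Theorem \ref{theo:main} a) fails.
\end{theo}

\begin{rem}{\rm
By (\ref{equ:decay}), the correlation decays exponentially in $\tau$, so that
its Fourier transform is analytic near the real axis. It is therefore enough to
know it on one band of frequencies. If $f$ is Gaussian, the field is ergodic and
a single infinite record gives the data almost surely. Covariances which are
\OPD's on $\R\times X$ of a given order $-2m$, with $m$ a positive integer, are
reduced to our case by differentiating the record $m$ times.}
\end{rem}

\section{Waves at high frequency}\label{sec:hf}

From now on, \OPD's are classical and of order $0$ unless otherwise stated,
$\sigma(E)$ is the principal symbol of $E$, and $\equiv$ means equality modulo
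compact operators.

\subsection{Half waves}

For $V=(w_0,w_1)$, put $V_\pm=(w_1\mp i\Lambda w_0)/\sqrt2$ and write
$V=[V_+,V_-]$. This identifies $\cH$ isometrically with $L^2\times L^2$, and
$(0,\varphi)=[\varphi,\varphi]/\sqrt2$. Scalar \OPD's act on both components.
We have $\Omega(t)=e^{-t\hat H}$ with
\begin{equation}\label{equ:gen}
\hat H=\diag(i\Lambda,-i\Lambda)+a\begin{pmatrix}1&1\\1&1\end{pmatrix}
+(\mbox{order }-1).
\end{equation}
A conjugation by ${\rm Id}+(\mbox{order }-1)$ removes the off-diagonal terms of
order $0$. Egorov's Theorem then gives the classical formula (see \cite{Le,CdV1})
\begin{equation}\label{equ:half}
\Omega(t)\equiv\diag\big(e^{-it\Lambda}Y_+(t),\,e^{it\Lambda}Y_-(t)\big),
\end{equation}
where $Y_\pm(t)$ are smooth families of \OPD's with principal symbols
\[ y_\pm(t,\rho)=\exp\Big(-\int_0^ta(\phi_{\pm s}\rho)\,ds\Big). \]
By dominated convergence, a locally bounded family of compact operators, such as
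the remainder in (\ref{equ:half}), defines a compact operator into
$L^2(I\times X)$ for every bounded interval $I$.

\subsection{Sources}

We put
\[ \cG h(t)=\int_0^\infty\dot G(s)h(t-s)\,ds,\qquad
\cV V(t)=1_{t>0}\,\dot w_V(t). \]
By (\ref{equ:decay}), $\cG$ is bounded on $L^2(\R\times X)$, and $\cV$ is bounded
from $\cH$ to this space. If $h\in L^2(\R\times X)$ has compact support, let
\[ V^h=\int\Omega(-t)(0,h(t))\,dt . \]
The causal solution of $Pw=h$ has velocity $\cG h$, and it equals $w_{V^h}$ once
the source has stopped. In particular, if $\theta(t)$ is a smooth step from $0$
to $1$, then
\begin{equation}\label{equ:step}
V^{P(\theta w_V)}=V .
\end{equation}

\begin{lemm}\label{lemm:local}
Fix $\rho\in S^\star X$, $t_1\in\R$, a sign $\pm$, and a neighbourhood $U$ of the
base point of $\phi_{\pm t_1}\rho$. Assume that $\theta'$ is supported close
enough to $t_1$ and that $\sigma(E)$ is supported close enough to $\rho$. For
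$\varphi\in L^2(X)$, define $V$ by $V_\pm=E\varphi$, $V_\mp=0$. Then
$\varphi\mapsto P(\theta w_V)$ is bounded into $L^2(\R\times X)$, and
$\varphi\mapsto(1-1_U)P(\theta w_V)$ is compact.
\end{lemm}
\begin{demo}
We have $P(\theta w_V)=2\theta'\dot w_V+(\theta''+2a\theta')w_V$, and
$V\mapsto w_V(t)$ is compact into $L^2$. By (\ref{equ:half}) and Egorov's
Theorem, $\varphi\mapsto(1-1_U)\dot w_V(t)$ is compact for $t\in\supp\theta'$.
\end{demo}

\subsection{The noise along the rays}

It is convenient to reverse time. Let $\check f(t)=f(-t)$, whose covariance
$\check K$ has principal symbol $k(x,\xi,-\omega)$. Put
$\kappa_-=\kappa$ and $\kappa_+(x,\xi)=\kappa(x,-\xi)$. The map
$\xi\mapsto-\xi$ permutes the rays and preserves the Liouville measure, so (H1)
holds for $\kappa_\pm$ if it holds for $\kappa$. The next operator is a truncated
form of the operator $\Pi$ of \cite{CdV1}.

\begin{lemm}\label{lemm:Pi}
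For $\theta\in C_c^\infty((t_0,\infty))$, the operator
$\Pi_\theta=\cV^\star\theta\check K\cV$ is, modulo compact operators, a diagonal
matrix of \OPD's with principal symbols
\[ \frac12\int\theta(t)\,\kappa_\pm(\phi_{\pm t}\rho)\,y_\pm(t,\rho)^2\,dt . \]
\end{lemm}
\begin{demo}
Only a compact set of positive times is involved, on which
\[ \cV V(t)\equiv2^{-1/2}\sum_\pm e^{\mp it\Lambda}Y_\pm(t)V_\pm . \]
Each term is a Fourier integral operator from $X$ to $\R\times X$ whose canonical
relation lies in $\{\omega=\mp|\xi|\}$. There the symbol of $\check K$ is
$\kappa_\pm$. The composition formula, and Egorov's Theorem for the part of
$\check K$ which acts in $x$ only, give
\[ \theta\check K\cV V\equiv2^{-1/2}\theta(t)\sum_\pm e^{\mp it\Lambda}\,
{\rm Op}(\kappa_\pm\circ\phi_{\pm t})Y_\pm(t)V_\pm . \]
This yields the diagonal entries. The other entries have the form
$\int E(t)e^{\pm2it\Lambda}E'(t)\,dt$, with $E,E'$ smooth compactly supported
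families of \OPD's. An integration by parts gains a factor $\Lambda^{-1}$, so
they are compact.
\end{demo}

\section{Predicting the record from its past}\label{sec:pred}

\subsection{A seminorm given by the data}

For $h\in L^2(\R\times X)$, consider the random variable
\[ \zeta(h)=\int u_t(-t,x)h(t,x)\,dt\,|dx|=\check f(\cG h); \]
the second equality comes from the symmetry of $\dot G$. Because of the time
reversal, large times in $h$ correspond to the remote past of the record.

\begin{defi}
Fix $T>0$. The {\rm past} $\cP$ is the closure, for the mean square norm, of the
space of the $\zeta(h')$ with $h'\in C_c^\infty((T+t_0,\infty)\times O)$. For
$V\in\cH$, the {\rm prediction seminorm} $N(V)$ is the norm of the orthogonal
projection of $\check f(\cV V)$ on $\cP$.
\end{defi}
Clearly
\begin{equation}\label{equ:upper}
N(V)\leq C\|V\| .
\end{equation}

When two models are compared, we use the same $T$ and $t_0$ for both. We also
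regard sources on $O$ as densities: in the model $j$, the source $h$ is the
function $h/|dx|_j$. Equality of the data means that the families $\zeta_1(h)$
and $\zeta_2(h)$, with $h$ compactly supported in $\R\times O$, have the same
covariance.

\begin{prop}\label{prop:equal}
If two models have the same data, then $N_1(V_1^h)=N_2(V_2^h)$ for all $h\in L^2$
with compact support in $(-\infty,T)\times O$.
\end{prop}
\begin{demo}
The function $\cG h-\cV V^h$ vanishes for $t>T$. For $h'$ as in the definition,
$\cG h'$ is supported in $t>T+t_0$. Hence $\zeta(h)-\check f(\cV V^h)$ is
orthogonal to $\cP$, and
\[ N(V^h)=\sup\big\{\,|\E(\zeta(h)\overline{\zeta(h')})|\ :\
\E|\zeta(h')|^2\leq1\big\}. \]
The right-hand side depends only on the data.
\end{demo}

\subsection{Virtual sensors}

\begin{lemm}\label{lemm:virtual}
For each $x\in\widehat O$, there are a neighbourhood $U$ of $x$ and $T'>t_0$
such that $\zeta(h)\in\cP$ for all $h\in L^2((T',\infty)\times U)$.
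\end{lemm}
\begin{demo}
This is clear if $x\in O$. Otherwise, choose $U\subset Q$ and $\ell$ such that
each point of $U$ is joined to $O\cap Q$ by a path in $Q$ of length less than
$\ell$. Let $\nu$ be a random variable orthogonal to $\cP$, and define
$z\in L^2(\R\times X)$ by $\int zh=\E(\zeta(h)\bar\nu)$. It vanishes on
$(T+t_0,\infty)\times O$. For $\varphi\in C_c^\infty(\R\times Q)$, we have
$\zeta(P\varphi)=\check f(\pa_t\varphi)=0$, so that $P^\star z=0$ on
$\R\times Q$. By Theorem \ref{theo:uc} a), $z$ vanishes on $(T',\infty)\times U$
with $T'=T+t_0+\ell$. Thus $\zeta(h)$ is orthogonal to every such $\nu$.
\end{demo}

\subsection{The lower bound}

The idea is to compare the amplitudes of a wave packet at two passages over the
extended array. The difference measures the noise received in between.
Below, $R$ denotes compact operators from $\cH$ into some Hilbert space.

\begin{prop}\label{prop:lower}
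Assume {\rm (H)}. There is a closed set $\cZ\subset S^\star X$ of measure zero
with the following property. For each scalar \OPD\ $E$ such that $\sigma(E)$
vanishes near $\cZ$, there are a constant $C$ and a compact operator $R$ with
\[ \|EV\|\leq CN(V)+\|RV\|,\qquad V\in\cH . \]
\end{prop}
\begin{demo}
Call $\rho$ {\it good} if, for each sign, there is a \OPD\ $E_\pm$, elliptic at
$\rho$, which satisfies an estimate $\|E_\pm V_\pm\|\leq CN(V)+\|RV\|$. The good
points form an open set; let $\cZ$ be its complement. A microlocal partition of
unity gives the stated estimate. It remains to show that almost every point is
good.

By (H) and Poincar\'e's recurrence theorem, almost every $\rho$ is recurrent in
both time directions and has an orbit which meets $\{\kappa_+>0\}$ and
$\{\kappa_->0\}$ and passes over some $x\in\widehat O$. Fix such a $\rho$ and a
sign, and take $U,T'$ from Lemma \ref{lemm:virtual}. A recurrent orbit returns at
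arbitrarily large times to each open set which it meets. So there are times
$T'<t_1<t_2<t_3$ such that $\phi_{\pm t_1}\rho$ and $\phi_{\pm t_3}\rho$ lie over
$U$, and $\kappa_\pm(\phi_{\pm t_2}\rho)>0$.

Let $\theta\in C_c^\infty((T',\infty),[0,1])$ rise from $0$ to $1$ near $t_1$ and
fall back near $t_3$, with $\theta(t_2)=1$. Let $E'$ be elliptic at $\rho$. We
choose them so that Lemma \ref{lemm:local} applies both at $t_1$ and at $t_3$.
For $\varphi\in L^2(X)$, define $V'$ by $V'_\pm=E'\varphi$, $V'_\mp=0$, and put
$h=1_UP(\theta w_{V'})$. Since $\cG P(\theta w_{V'})=\pa_t(\theta w_{V'})$, we get
\[ \cG h=\theta\cV V'+R_1\varphi \]
with $R_1$ compact. The variable $\zeta(h)$ belongs to $\cP$ and has norm at most
$C\|\varphi\|$. Hence
\[ |\langle\check K\cV V\,|\,\theta\cV V'+R_1\varphi\rangle|
=|\E(\check f(\cV V)\overline{\zeta(h)})|\leq CN(V)\|\varphi\| . \]
Taking the supremum over $\varphi$, we obtain
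\[ \|E'^\star(\Pi_\theta V)_\pm\|\leq CN(V)+\|R_1^\star\check K\cV V\| . \]
The symbol of Lemma \ref{lemm:Pi} is positive at $\rho$, so $\rho$ is good.
\end{demo}

\subsection{Few waves escape the prediction}

\begin{lemm}\label{lemm:count}
Assume {\rm (H)}, and fix a compact operator $R$ and a constant $L$. Let
${\mathcal E}_n$, $n\geq1$, be finite dimensional subspaces of $\cH$ on which
\[ N(V)\leq\|RV\|,\qquad\|\Lambda V\|\leq Ln\|V\| . \]
Then $\dim{\mathcal E}_n=o(n^d)$.
\end{lemm}
\begin{demo}
Given $\eta>0$, choose a \OPD\ $E$ with $\sigma(E)=1$ near $\cZ$ and
$\int_{S^\star X}|\sigma(E)|^2\leq\eta$. By Proposition \ref{prop:lower},
$\|(1-E)V\|\leq\|R'V\|$ on ${\mathcal E}_n$, with $R'$ compact and independent of
$n$. Hence $\|(1-E)V\|\leq\|V\|/4$ on a subspace ${\mathcal E}'_n$ of bounded
codimension in ${\mathcal E}_n$. Let ${\bf 1}_n$ be the spectral projector of
$\Lambda$ on $[0,4Ln]$. On ${\mathcal E}'_n$ we have
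$\|V-{\bf 1}_nV\|\leq\|V\|/4$, and therefore $\|{\bf 1}_nEV\|\geq\|V\|/2$. Thus
\[ \dim{\mathcal E}'_n\leq4\,{\rm Trace}({\bf 1}_nEE^\star{\bf 1}_n). \]
The local Weyl law gives $\limsup n^{-d}\dim{\mathcal E}_n\leq C\eta$, with $C$
independent of $\eta$.
\end{demo}

\section{Recovering the metric}\label{sec:metric}

We consider two models as in Theorem \ref{theo:main}, with distances $d_1,d_2$.

\subsection{Wave packets and a filter}\label{ssec:packets}

Let $B\in O$ and $\xi\in T_B^\star O\setminus0$. In coordinates near $B$, take a
cutoff $\beta\in C_c^\infty(O)$ equal to $1$ on a small cube centered at $B$. Let
${\mathcal F}_n$ be the space of the densities with coefficient
\[ \varphi(x)=\beta(x)\sum_{|m/n-\xi|\leq\delta}c_m\,e^{im\cdot x}, \]
where $m$ runs over the Fourier lattice of the cube. We have
$\dim{\mathcal F}_n\geq cn^d$ for large $n$, and $\|\varphi\|^2$ is comparable to
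$\sum|c_m|^2$. We write $o(1)$ for a quantity whose norm is $o(1)\|\varphi\|$ as
$n\to\infty$, uniformly for $\varphi\in{\mathcal F}_n$.

At the scale $1/n$, these functions are uniformly microlocalized in the set
$\Gamma=\supp\beta\times\{|\xi'-\xi|\leq\delta\}$, which is an arbitrarily small
neighbourhood of $(B,\xi)$. Indeed, non-stationary phase gives $O(n^{-\infty})$
errors for each of the $O(n^d)$ terms. So $E\varphi=o(1)$ if $E$ is compact, or
if $E$ is a \OPD\ whose principal symbol vanishes near $\Gamma$. Let
$\gamma\in C_c^\infty((0,\infty))$ be equal to $1$ near the values of both norms
$|\cdot|_{g_j}$ on $\Gamma$. Then $\gamma(\Lambda_j/n)\varphi=\varphi+o(1)$.

Write $\gamma(\lambda)=\int\psi(t)e^{it\lambda}dt$. Bernstein's inequality gives
$\|\psi^{(l)}\|_{L^1}\leq C^{l+1}$. Given $\alpha\in(0,1)$, take cutoffs
$\theta_n\in C_c^\infty((-\alpha,\alpha))$, equal to $1$ on
$[-\alpha/2,\alpha/2]$, with $|\theta_n^{(l)}|\leq(Cn)^l$ for $0\leq l\leq n$
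(\cite{Ho}, Theorem 1.4.2). We put
\[ \psi_n(t)=n\psi(nt)\theta_n(t),\qquad J_j=\int\psi_n(t)\,\Omega_j(-t)\,dt . \]
(Time mollifiers with small support are also used in \cite{Yl}.) By Leibniz's rule,
\begin{equation}\label{equ:psi}
\|\psi_n^{(l)}\|_{L^1}\leq C(Cn)^l,\qquad0\leq l\leq n .
\end{equation}
The filter $J_j$ commutes with $\Omega_j(t)$, and $V_j^{\psi_n*h}=J_jV_j^h$. By
(\ref{equ:gen}), $\Omega(-t)=\diag(e^{it\Lambda},e^{-it\Lambda})+O(|t|)$ in norm
for $|t|\leq1$, and $J\hat H=-\int\psi_n'(t)\Omega(-t)dt$. Hence
\begin{equation}\label{equ:J}
J_j=\diag(\gamma(\Lambda_j/n),0)+O(1/n),\qquad\|J_j\Lambda_j\|\leq Cn .
\end{equation}

For $r>0$ and $\varphi\in{\mathcal F}_n$, we define
\[ h_0(t)=\psi_n(t+r)\varphi,\qquad W_j=2^{-1/2}\,\Omega_j(r)[\varphi,0]. \]
Since $V_j^{h_0}=\Omega_j(r)J_j(0,\varphi)$, we have
\begin{equation}\label{equ:W}
V_j^{h_0}=W_j+o(1),\qquad J_jW_j=W_j+o(1),\qquad\|W_j\|\geq c\|\varphi\| .
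\end{equation}
Let $\rho_j=\phi_r^j(B,\xi)$. If $\sigma(E)=1$ near $\rho_j$ and $\Gamma$ is small
enough, (\ref{equ:half}) and Egorov's Theorem give
\begin{equation}\label{equ:loc}
W_j=[E(W_j)_+,0]+o(1).
\end{equation}

The filter bounds the frequency of a wave even after an exponential loss:

\begin{lemm}\label{lemm:freq}
For each $b>0$ there is $L$, independent of $n$, such that $V=J\widetilde V$ and
$\|\widetilde V\|\leq e^{bn}\|V\|$ imply $\|\Lambda V\|\leq Ln\|V\|$.
\end{lemm}
\begin{demo}
Let $v(t)=\Omega(t)V=\int\psi_n(s+t)\Omega(-s)\widetilde V\,ds$. For $|t|\leq1$ we
have $\|v(t)\|\leq C\|V\|$, and (\ref{equ:psi}) gives
$\|v^{(n)}(t)\|\leq(C_1n)^n\|V\|$ with $C_1=C_1(b)\geq1$. Put $\ell=1/(eC_1)$.
Since $n!\geq(n/e)^n$, the Taylor polynomial $p$ of $v$ at $0$, of degree $n-1$,
satisfies $\|p-v\|\leq\|V\|$ on $[-\ell,\ell]$. Bernstein's inequality for
polynomials gives, for $n\geq2$,
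\[ \|\hat HV\|=\|p'(0)\|\leq\frac n\ell\sup_{[-\ell,\ell]}\|p\|\leq C_2n\|V\| . \]
For $n=1$ the same bound is that on $v'(0)$. We conclude by (\ref{equ:gen}).
\end{demo}

\subsection{Equality of the distances}

\begin{prop}\label{prop:dist}
Let $A,B\in O$, $\xi\in T_B^\star O\setminus0$ and $r>0$, and let $x_j\in X_j$ be
the base point of $\rho_j=\phi_r^j(B,\xi)$. Then $d_1(A,x_1)=d_2(A,x_2)$.
\end{prop}
\begin{demo}
By symmetry, it is enough to rule out
\[ d_2(A,x_2)<s<d_1(A,x_1). \]
We will send a packet from $B$ and cancel it in the second medium by a source near
$A$. In the first medium this source is too far away to reach the packet.

\smallskip
{\it Step 1: the cutoffs.} Take $T=s+2$. The set $\cZ_1$ of Proposition
\ref{prop:lower} has empty interior. After moving $(B,\xi)$ a little, we can
assume that the direction $\rho_1$ is not in $\cZ_1$. Choose $\alpha\in(0,1)$, a
neighbourhood $U_0\Subset O$ of $A$, and $\chi\in C^\infty(X_1)$ equal to $1$ near
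$x_1$, such that $d_1(U_0,\supp\chi)>s+\alpha$. Let $E$ be a \OPD\ with
$\sigma(E)=1$ near $\rho_1$ and $\sigma(E)=0$ near $\cZ_1$. Define $\cM$ on $\cH_1$
by $\cM(w_0,w_1)=E(\chi w_0,\chi w_1)$. Modulo a compact operator, $\cM$ is the
scalar \OPD\ $E\chi$. Hence
\begin{equation}\label{equ:M}
\|\cM V\|\leq C_0N_1(V)+\|RV\|,\qquad V\in\cH_1,
\end{equation}
with $R$ compact. By finite speed of propagation,
\begin{equation}\label{equ:speed}
\cM V_1^h=0\quad\mbox{if}\quad
\supp h\subset[-s-\alpha,s+\alpha]\times\overline{U_0}.
\end{equation}

\smallskip
{\it Step 2: cancelling the packet in $X_2$.} Apply Lemma \ref{lemm:cost} in the
second medium to $A$, $x_2$, $s$ and $U_0$. It provides a neighbourhood $D=I\times U$
of $(0,x_2)$. Let $\theta$ be a step from $0$ to $1$ with $\theta'$ supported in
$I$ and close to $0$. We use the packets of Section \ref{ssec:packets}, with
$\Gamma$ small, and put $F=1_UP_2(\theta w_{W_2})$. By (\ref{equ:step}),
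(\ref{equ:loc}) and Lemma \ref{lemm:local},
\[ \|F\|\leq C\|\varphi\|,\qquad V_2^F=W_2+o(1),\qquad\cM W_1=W_1+o(1). \]
Let $M$ be a large constant. Lemma \ref{lemm:cost}, with $\mu=Mn$, gives a source
$h_1\in L^2((-s,s)\times U_0)$, linear in $\varphi$, such that
\[ \|h_1\|\leq e^{CMn}\|\varphi\|,\qquad
\|\Lambda_2^{-1}(V_2^F-V_2^{h_1})\|\leq\frac C{Mn}\|\varphi\| . \]
The source $h=\psi_n*(h_0-h_1)$ has compact support in $(-\infty,T)\times O$, and
\[ V_2^h=J_2(V_2^{h_0}-V_2^F)+J_2(V_2^F-V_2^{h_1}). \]
By (\ref{equ:J}) and (\ref{equ:W}), $\|V_2^h\|\leq CM^{-1}\|\varphi\|+o(1)$, with
$C$ independent of $M$ and $n$.

\smallskip
{\it Step 3: the same source in $X_1$.} Put $V=V_1^h$. Proposition
\ref{prop:equal} and (\ref{equ:upper}) give
\begin{equation}\label{equ:small}
N_1(V)\leq C_1M^{-1}\|\varphi\|+o(1).
\end{equation}
On the other hand, (\ref{equ:speed}) applies to $\psi_n*h_1$, so that
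$\cM V=\cM J_1V_1^{h_0}=W_1+o(1)$. With (\ref{equ:M}) we get
\[ c\|\varphi\|\leq C_0C_1M^{-1}\|\varphi\|+\|RV\|+o(1). \]
We now fix $M\geq4C_0C_1/c$. For $n$ large and all $\varphi\in{\mathcal F}_n$,
\begin{equation}\label{equ:big}
\|\varphi\|\leq\frac2c\,\|RV\| .
\end{equation}

\smallskip
{\it Step 4: counting.} By (\ref{equ:big}), the linear map $\varphi\mapsto V$ is
injective. Its image ${\mathcal E}_n$ has dimension at least $c'n^d$. By
(\ref{equ:small}) and (\ref{equ:big}), $N_1(V)\leq C\|RV\|$ on ${\mathcal E}_n$.
Finally $V=J_1\widetilde V$ with $\widetilde V=V_1^{h_0-h_1}$, and (\ref{equ:big})
gives $\|\widetilde V\|\leq e^{bn}\|V\|$ for a fixed $b$. By Lemma
\ref{lemm:freq}, $\|\Lambda_1V\|\leq Ln\|V\|$ on ${\mathcal E}_n$. This contradicts
Lemma \ref{lemm:count}.
\end{demo}

\subsection{Proof of Theorem \ref{theo:main} a)}

We use the representation of a manifold by distance functions, as in
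\cite{KKL,HLOS}.

For small $r$ we have $x_2\in O$, and the choice $A=x_2$ in Proposition
\ref{prop:dist} gives $x_1=x_2$. So the two geodesics have the same initial
velocity $v$, and $|\xi|_{g_1}=\xi(v)=|\xi|_{g_2}$. Thus $g_1=g_2$ on $O$, and
\begin{equation}\label{equ:exp}
d_1(A,\exp_B^1v)=d_2(A,\exp_B^2v),\qquad A,B\in O,\ v\in T_BO .
\end{equation}

The map $\mathsf r_j:x\mapsto d_j(\cdot,x)|_O$ is injective on $X_j$. Indeed,
suppose that $\mathsf r_j(x)=\mathsf r_j(x')$. Take $A\in O$ with $A\neq x$, and
$A'\in O$ in the interior of a minimizing geodesic from $A$ to $x$. Then
$d_j(A,x')=d_j(A,A')+d_j(A',x')$, so this geodesic continues to $x'$. It reaches
$x'$ after the length $d_j(A,x)$, and hence $x'=x$.

The exponential maps are onto, so by (\ref{equ:exp}) $\mathsf r_1$ and
$\mathsf r_2$ have the same image. The bijection
$\Phi=\mathsf r_2^{-1}\circ\mathsf r_1$ satisfies
\[ \Phi\circ\exp_B^1=\exp_B^2,\qquad B\in O, \]
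and is the identity on $O$. Given $x\in X_1$, a choice of $B$ outside the cut locus
of $x$ shows that $\Phi$ is smooth near $x$. Moreover, $\Phi$ maps each geodesic
which meets $O$ to a geodesic of the same speed. So the quadratic forms
$\Phi^\star g_2$ and $g_1$ agree on the non-empty open set
$\{v\in T_xX_1:\exp_x^1v\in O\}$, and they are equal. \hfill$\square$

\section{Recovering the damping and the source}\label{sec:source}

\subsection{Proof of Theorem \ref{theo:main} b)}

We identify the two manifolds by $\Phi$, so that $\Lambda_1=\Lambda_2=\Lambda$.
Take $T=1$. Let $(B,\xi)$ and $r>0$ be such that $B\in O$ and the base point $x$ of
$\phi_r(B,\xi)$ is in $O$. Suppose that $y_+^1(r,B,\xi)\neq y_+^2(r,B,\xi)$. As
before, we can assume that $\phi_r(B,\xi)\notin\cZ_1$. For $\Gamma$ small and $n$
large, (\ref{equ:half}) gives $\|W_1-W_2\|\geq c\|\varphi\|$.

Let $\chi\in C_c^\infty(O)$ be equal to $1$ near $x$, and put
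\[ \varphi'=\sqrt2\,\chi\,(W_2)_+,\qquad h(t)=h_0(t)-\psi_n(t)\varphi' . \]
By (\ref{equ:J}), (\ref{equ:W}) and (\ref{equ:loc}), we have
$J_j(0,\varphi')=W_2+o(1)$ for both $j$. So $V_j^h=W_j-W_2+o(1)$, and Proposition
\ref{prop:equal} gives $N_1(W_1-W_2)=o(1)$. Proposition \ref{prop:lower} and
(\ref{equ:loc}) then give $W_1-W_2=o(1)$, a contradiction. Hence $b=a_1-a_2$ has
zero integral over each geodesic segment with ends in $O$. If $b$ is constant, it
vanishes.

Assume now that the flow is Anosov, and let $\mathsf c$ be a closed geodesic. Let
$\delta>0$. By the specification property \cite{Bo}, there is $T_\delta$ such that,
for each integer $m$, some geodesic segment with ends in $O$ follows $\mathsf c$
during $m$ periods at distance at most $\delta$, its remaining length being at most
$T_\delta$. So $m|\int_{\mathsf c}b|\leq C\delta m+CT_\delta$. Letting $m\to\infty$
and then $\delta\to0$, we get $\int_{\mathsf c}b=0$. On an Anosov manifold, a smooth
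function with zero integral over every closed geodesic vanishes \cite{DS}.
\hfill$\square$

\subsection{Proof of Theorem \ref{theo:source}}

Let $q$ be the difference of the two strengths. For $\tau\geq0$, the difference of
the two correlations is the kernel of
\[ \hat C(\tau)=\int_0^\infty\dot G(s+\tau)\,q\,\dot G(s)\,ds , \]
and $\hat C(-\tau)=\hat C(\tau)^\star$. The operator
$\int_\R\hat C(\tau)d\tau=G_\infty qG_\infty$ has the constant kernel
$\int q/(\int2a)^2$. It vanishes on $O\times O$, so $\int q=0$ and
$G_\infty qG_\infty=0$. For all real $\tau$, we put
\[ S(\tau)=\int_0^\infty\dot G(s)\,q\,G(s+\tau)\,ds,\qquad S=S(0). \]
The operator $S$ is compact, and $S+S^\star=G_\infty qG_\infty=0$. We will show that
it is also triangular.

For $h\in C_c^\infty(O)$, the function $w(\tau)=S(\tau)^\star h$ solves $Pw=0$ on
$\R\times X$. On $(0,\infty)\times O$ we have $\dot w=\hat C(\tau)h=0$, and
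$w(\tau)\to G_\infty qG_\infty h=0$ as $\tau\to\infty$. So $w$ vanishes there. By
Theorem \ref{theo:uc} a), it vanishes on $X$ for large times, and hence for all
times. Therefore $S(\tau)\varphi=0$ on $O$ for all $\tau\in\R$ and
$\varphi\in L^2(X)$.

Fix $A\in O$, and let $1_r$ be the multiplication by the indicator function of the
ball of center $A$ and radius $r$. Suppose that $1_r\varphi=0$, and put
$v(t)=G(-t)\varphi$. The function
\[ z(t)=S(-t)\varphi=\int_0^\infty\dot G(s)\,q\,v(t-s)\,ds \]
solves $Pz=q\dot v$. By finite speed of propagation, $v=0$ in the double cone
$\{d(A,x)+|t|<r\}$. In this cone, $z$ therefore agrees with the solution of $Pw=0$
which has the same Cauchy data. Since $z=0$ on $\R\times O$, Theorem \ref{theo:uc} a)
gives $1_rz(0)=0$. Thus $1_rS(1-1_r)=0$. As $S$ is skew-adjoint, it commutes with
all the $1_r$.

An eigenspace of $S$ for a non-zero eigenvalue is finite dimensional and invariant
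under the $1_r$. Spheres have measure zero, so these projectors go continuously from
$0$ to the identity on that eigenspace. Their rank is then constant, and the
eigenspace is trivial. So $S=0$.

Finally, $\ddot G=-2a\dot G+\Delta G=-2\dot Ga+G\Delta$. Integrating the derivative
of $\dot Gq\dot G$ over $(0,\infty)$, in the weak sense, we get
\[ q=2(a\hat C(0)+\hat C(0)a)-\Delta S^\star-S\Delta=2(a\hat C(0)+\hat C(0)a). \]
Since $a>0$, this equation has only one bounded solution, the multiplication
$\hat C(0)=q/4a$. Now apply $\hat C(0)$ to the constant function $1$. From
$\dot G(s)1=1-2G(s)a$, we obtain
\[ \frac q{4a}=\hat C(0)1=G_\infty q-2Sa=0 . \]
This proves the theorem. \hfill$\square$

\section{A counterexample}\label{sec:counter}

We prove Theorem \ref{theo:counter} by reflecting a warped product. Warped products
were used for problems with disjoint data in \cite{DKN} and in \cite{Yl}, where a
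finer construction gives manifolds which are not isometric at all.

Let $\delta>0$ be small. Choose a smooth function $F_1$ on $[0,\pi]$, with
$\sin r\leq F_1(r)\leq2$, which equals $\sin r$ for $|r-\pi/2|\geq\delta$ and is
different from $F_2(r)=F_1(\pi-r)$. On $S^d$, take the metrics
$g_j=dr^2+F_j(r)^2g_{S^{d-1}}$, with their Riemannian volumes, and $a=1$. The array
is the cap $O=\{r<\pi/2-\delta\}$. In both models the noise is white, with the same
strength $q$, positive exactly on the cap $O'=\{r>\pi/2+\delta\}$.

Fix a spherical harmonic and a non-real spectral parameter. Let $e_0$ and $e_\pi$ be
the solutions of the radial equation of $g_1$ which are regular at $0$ and at $\pi$.
We can normalize them so that $e_0(r)=e_\pi(\pi-r)$ for $r<\pi/2-\delta$. The
regular solutions for $g_2$ are $e_\pi(\pi-r)$ and $e_0(\pi-r)$. Both pairs have the
same Wronskian $\mathsf w=F_1^{d-1}(e_0'e_\pi-e_0e_\pi')$. For $r$ in the first cap
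and $r'$ in the second, the two radial Green functions are
\[ e_0(r)e_\pi(r')/\mathsf w\qquad\mbox{and}\qquad
e_\pi(\pi-r)e_0(\pi-r')/\mathsf w , \]
which are equal. So the two resolvents have the same kernel on $O\times O'$. By the
spectral theorem, the same holds for $\dot G_j(t)$. Hence the two models have the
same data.

An isometry which is the identity on $O$ is the identity in polar coordinates, which
is impossible since $F_1\neq F_2$.

The complement of $\widehat O$ is a round cap smaller than a hemisphere, so (H2)
holds. A geodesic which enters $O$ has a Clairaut constant less than $\cos\delta$,
while $F_j\geq\cos\delta$ in the band $|r-\pi/2|\leq\delta$. It therefore crosses
the band and enters $O'$. So the rays which miss the noise stay over the band, and
their proportion is $O(\delta)$. \hfill$\square$

\section{Open problems}\label{sec:open}

We have not settled the following questions.
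\begin{itemize}
\item Can (H2) be removed for white noises? Is it enough that one of the two models
satisfies (H)?
\item Are a variable damping and the density $|dx|$ determined under (H) alone?
\item Does Theorem \ref{theo:main} extend to manifolds with boundary, with the noise
acting on the boundary, and to elastic waves?
\item Our proof is by contradiction. What is the stability of the reconstruction,
and how does its error depend on the length of the record?
\end{itemize}

\section{Appendix: unique continuation}\label{sec:uc}

Part a) of the next theorem is due to Tataru \cite{Ta} (see \cite{LL2}, Theorem
3.21), and part b) to Laurent and L\'eautaud \cite{LL1}. Both hold for $P$ and for
$P^\star=\pa_t^2-2a\pa_t-\Delta$.

\begin{theo}\label{theo:uc}
Let $U_0$ be a neighbourhood of a point $x_0\in X$.

a) Assume that $x_0$ is joined to $x_1$ by a path of length less than $s$ in an open
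set $Q$. Then each $L^2$ solution on $(-s,s)\times Q$ which vanishes on
$(-s,s)\times(U_0\cap Q)$ vanishes near $(0,x_1)$.

b) If $d(x_0,x_1)<s$, there are a neighbourhood $D=I\times U$ of $(0,x_1)$ and a
constant $C$ such that, for all $\mu\geq C$ and all $H^1$ solutions $z$ on
$(-s,s)\times X$,
\[ \|z\|_{L^2(D)}\leq e^{C\mu}\|z\|_{L^2((-s,s)\times U_0)}
+\frac C\mu\|z\|_{H^1((-s,s)\times X)} . \]
\end{theo}

Let us explain how this form follows from the semi-global theorem of \cite{LL1},
Section 1.2. Consider a wave operator with smooth coefficients independent of time,
and a compact region swept out by non-characteristic graphs $\Sigma_\epsilon$,
$0\leq\epsilon\leq1$, with a common boundary. That theorem bounds the $L^2$ norm of a
solution near the region by $Ce^{C\mu}$ times its $H^1$ norm near $\Sigma_0$, plus
$C/\mu$ times its $H^1$ norm on a fixed neighbourhood of the region.

Take Fermi coordinates $(l,y)$ along a minimizing geodesic from $x_0$ to $x_1$, of
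length $\ell<s'<s$. Let $p$ be smooth and even, positive on $(-1,1)$, with $p(0)=\ell$,
$p(1)=0$ and $\sup|p'|<s'$. For small $b$, the graphs
\[ l=\epsilon\,p\Big(\sqrt{t^2/s'^2+|y|^2/b^2}\Big) \]
are non-characteristic, $\Sigma_0\subset(-s,s)\times U_0$, and
$(0,x_1)\in\Sigma_1$. This is the foliation used in \cite{LL1,LL2}.

To replace the $H^1$ norm near $\Sigma_0$ by an $L^2$ norm, apply the estimate to the
mollification $z_\mu$ of $z$ in time, at the scale $1/\mu$. By elliptic regularity,
$z_\mu$ is smooth, and its $H^1$ norm near $\Sigma_0$ is at most
$C\mu^2\|z\|_{L^2((-s,s)\times U_0)}$. Moreover
$\|z-z_\mu\|_{L^2(D)}\leq C\mu^{-1}\|z\|_{H^1}$. Mollification in time also reduces
a) to smooth solutions.

By duality, we get the cost of approximate control.

\begin{lemm}\label{lemm:cost}
In the situation of Theorem \ref{theo:uc} b), there is $C$ such that, for each
$\mu\geq C$, there is a linear map $F\mapsto h$ from $L^2(D)$ to
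$L^2((-s,s)\times U_0)$ with
\[ \|h\|\leq e^{C\mu}\|F\|,\qquad\|\Lambda^{-1}(V^F-V^h)\|\leq\frac C\mu\|F\| . \]
\end{lemm}
\begin{demo}
Let $S_1$ and $S_0$ be the restrictions of $h\mapsto\Lambda^{-1}V^h$ to $L^2(D)$ and
to $L^2((-s,s)\times U_0)$. For $Z\in\cH$, both $S_1^\star Z$ and $S_0^\star Z$ are
restrictions of the function $z$ defined by
$\langle h|z\rangle=\langle V^h|\Lambda^{-1}Z\rangle$. Since $V^{P\varphi}=0$ for
test functions $\varphi$, we have $P^\star z=0$. As $z(t)$ is the second Cauchy
component of $\Omega(-t)^\star\Lambda^{-1}Z$, (\ref{equ:gen}) gives
$\|z\|_{H^1((-s,s)\times X)}\leq C\|Z\|$. Hence
\[ \|S_1^\star Z\|\leq e^{C\mu}\|S_0^\star Z\|+C\mu^{-1}\|Z\| . \]
So the map $(e^{C\mu}S_0^\star Z,\,C\mu^{-1}Z)\mapsto S_1^\star Z$ extends to an
operator of norm at most $\sqrt2$. Taking adjoints, we get
$S_1=e^{C\mu}S_0D_1+C\mu^{-1}D_2$ with $\|D_1\|,\|D_2\|\leq\sqrt2$. We take
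$h=e^{C\mu}D_1F$ and increase $C$.
\end{demo}

\begin{thebibliography}{99}

\bibitem{AHN} A. Agaltsov, T. Hohage \& R. Novikov,
Global uniqueness in a passive inverse problem of helioseismology.
{\em Inverse Problems,} 36:055004 (2020).

\bibitem{Ak} H. Akaike,
Markovian representation of stochastic processes by canonical variables.
{\em SIAM J. Control,} 13:162--173 (1975).

\bibitem{BGP} C. Bardos, J. Garnier \& G. Papanicolaou,
Identification of Green's functions singularities by cross correlation of noisy signals.
{\em Inverse Problems,} 24:015011 (2008).

\bibitem{BK} M. Belishev \& Y. Kurylev,
To the reconstruction of a Riemannian manifold via its spectral data (BC-method).
{\em Comm. Partial Differential Equations,} 17:767--804 (1992).

\bibitem{Bo} R. Bowen,
Periodic orbits for hyperbolic flows.
{\em Amer. J. Math.,} 94:1--30 (1972).

\bibitem{CdV1} Y. Colin de Verdi\`ere,
Mathematical models for passive imaging I: general background.
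arXiv:math-ph/0610043 (2006).

\bibitem{CdV2} Y. Colin de Verdi\`ere,
Semiclassical analysis and passive imaging.
{\em Nonlinearity,} 22:R45--R75 (2009).

\bibitem{DS} N. Dairbekov \& V. Sharafutdinov,
Some problems of integral geometry on Anosov manifolds.
{\em Ergodic Theory Dynam. Systems,} 23:59--74 (2003).

\bibitem{DKN} T. Daud\'e, N. Kamran \& F. Nicoleau,
Non-uniqueness results for the anisotropic Calder\'on problem with data measured on
disjoint sets.
{\em Ann. Inst. Fourier,} 69:119--170 (2019).

\bibitem{FK} A. Feizmohammadi \& K. Krupchyk,
Inverse spectral problems with sparse data and applications to passive imaging on
manifolds. arXiv:2507.22723 (2025).

\bibitem{GP} J. Garnier \& G. Papanicolaou,
Passive Imaging with Ambient Noise.
{\em Cambridge Univ. Press,} 2016.

\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen \& T. Saksala,
Correlation based passive imaging with a white noise source.
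{\em J. Math. Pures Appl.,} 116:132--160 (2018).

\bibitem{Ho} L. H\"ormander,
The Analysis of Linear Partial Differential Operators I--IV.
{\em Springer,} 1983--1985.

\bibitem{KKL} A. Katchalov, Y. Kurylev \& M. Lassas,
Inverse Boundary Spectral Problems.
{\em Chapman \& Hall/CRC,} 2001.

\bibitem{LNOY} M. Lassas, M. Nursultanov, L. Oksanen \& L. Ylinen,
Disjoint data inverse problem on manifolds with quantum chaos bounds.
arXiv:2303.13342 (2023).

\bibitem{LO} M. Lassas \& L. Oksanen,
Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data
on disjoint sets.
{\em Duke Math. J.,} 163:1071--1103 (2014).

\bibitem{LL1} C. Laurent \& M. L\'eautaud,
Quantitative unique continuation for operators with partially analytic coefficients.
Application to approximate control for waves.
{\em J. Eur. Math. Soc.,} 21:957--1069 (2019); arXiv:1506.04254.

\bibitem{LL2} C. Laurent \& M. L\'eautaud,
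Lectures on unique continuation for waves. arXiv:2307.02155 (2023).

\bibitem{Le} G. Lebeau,
\'Equation des ondes amorties. In {\em Algebraic and Geometric Methods in Mathematical
Physics,} 73--109, Kluwer, 1996.

\bibitem{LP} A. Lindquist \& G. Picci,
Linear Stochastic Systems.
{\em Springer,} 2015.

\bibitem{MH} B. M\"uller \& T. Hohage,
Uniqueness in passive imaging from two-surface covariance measurements.
arXiv:2612.04202 (2026).

\bibitem{Ta} D. Tataru,
Unique continuation for solutions to PDE's; between H\"ormander's theorem and
Holmgren's theorem.
{\em Comm. Partial Differential Equations,} 20:855--884 (1995).

\bibitem{Yl} L. Ylinen,
Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral
threshold. arXiv:2610.00871 (2026).

\bibitem{Zw} M. Zworski,
Semiclassical Analysis.
{\em Amer. Math. Soc.,} 2012.

\end{thebibliography}

\end{document}
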